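\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The Wiener criterion for vectorial minimizers]{The Wiener criterion for vector-valued minimizers with conformal growth and Morrey data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vector-valued minimizers of integrals $\int F(x,u,Du)\,dx$ with $n$-growth in an arbitrary bounded open subset of $\mr^n$. The principal part of $F$ is coercive, $n$-homogeneous in the gradient and H\"older continuous in $(x,u)$. No convexity, diagonal structure or rotational symmetry is assumed. The lower order terms have controlled growth and Morrey data.

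We prove that minimizers are globally bounded, whatever the boundary, and that the classical Wiener test characterizes the regular boundary points. Maz'ya's modulus of continuity holds as well. Both boundedness and the Wiener test fail for measurable coefficients, already for linear symmetric systems in the plane.
\end{abstract}

\maketitle

\section{Introduction}

This article determines the boundary points at which solutions of general vectorial variational problems with conformal growth attain their Dirichlet data. We consider minimizers $u\in g+W^{1,n}_0(\Omega;\mr^N)$ of
\begin{equation}\label{F}
\mathcal F(u)=\int_\Omega F(x,u,Du)\,dx+\int_\Omega u\cdot d\nu ,
\end{equation}
where $\Omega\subset\mr^n$, $n\ge2$, is \textit{any} bounded open set, $N\geq1$, and $\nu$ is a vector measure of Morrey type. Up to lower order terms, $F$ is a coercive integrand $f(x,u,Du)$, positively homogeneous of degree $n$ in $Du$. Examples are the energy $\mu|Du|^2+(\lambda+\mu)(\mathrm{div\,}u)^2$ of the planar Lam\'e system, the $n$-energy of maps into $\mr^N$ with a Riemannian metric, and polyconvex integrands such as $|Du|^n+|\det Du|$.

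For a single equation of $m$-Laplace type the answer is classical. A boundary point is regular exactly when the Wiener integral of the $m$-capacity diverges there. This is due to Wiener \cite{Wie} for the Laplacian and to Littman, Stampacchia and Weinberger \cite{LSW} for measurable coefficients. In the nonlinear case sufficiency was proved by Maz'ya \cite{Ma70} and Gariepy and Ziemer \cite{GZ}, and necessity by Lindqvist and Martio \cite{LM} and Kilpel\"ainen and Mal\'y \cite{KM}. Byun, Palagachev and Shin \cite{BPS}, whose work is our starting point, obtained global boundedness and H\"older continuity for equations with controlled growth and Morrey data when the complement is uniformly $m$-thick. See also \cite{AP} for a recent parabolic criterion. All these proofs rest on truncation or comparison.

Neither tool is available for general systems. When the growth exponent $m$ is less than $n$, even interior boundedness may fail \cite{DG,SY}, while for $m>n$ continuity follows from the Sobolev embedding. So $m=n$ is the natural exponent for a theory without structure conditions. There, interior H\"older continuity goes back to Morrey \cite{Mo}, and Widman's hole-filling method \cite{Wid} carries it up to a uniformly thick boundary. The closest exact result without a maximum principle that we know is \textit{linear}: Maz'ya \cite{Ma02} proved the Wiener test for strongly elliptic operators with constant coefficients whose order equals the dimension. Luo and Maz'ya \cite{LuM} treated certain Lam\'e systems in $\mr^3$. For scalar quasiminimizers, Bj\"orn \cite{Bj} gave a sufficient condition with a larger exponent than Wiener's. Recent boundary results for the $m$-Laplace system, such as \cite{GWZ}, use its special structure and a smooth boundary.

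We prove that for $m=n$ the scalar picture holds for the general integrals \eqref{F}. Minimizers are \textit{globally bounded in every bounded open set} (Theorem~\ref{thm1}). They satisfy \textit{Maz'ya's estimate} at every boundary point (Theorem~\ref{thm2}), and the resulting Wiener condition is also \textit{necessary} (Theorem~\ref{thm3}). To our knowledge, this is the first Wiener criterion for nonlinear vectorial problems without structure conditions. In particular, for minimizers with $m=n$ the conclusions of \cite{BPS} extend to systems, with no geometric hypothesis for boundedness and a weaker one for H\"older continuity (Corollary~\ref{crl}). We make no claim about $m<n$ or about solutions that are not local minimizers.

These results cannot follow from growth and coercivity alone. Example~\ref{ex} gives a linear symmetric system in the plane, with measurable coefficients and smooth data, whose solution is unbounded near a point satisfying Wiener's condition. The difficulty is the following. Where the complement is thin, a minimizer is almost constant at each scale, and this constant drifts slowly as the scale shrinks. Energy estimates give no information on the \textit{direction} of the drift.

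We control the direction by a Finsler distance $d$ on $\mr^N$, built from the energy of long annuli. The main step, Lemma~\ref{lemT}, is a substitute for truncation. It says that composition with a map which is $1$-Lipschitz for such distances almost does not increase the energy, provided a small \textit{uniform} correction is allowed. As a consequence, the $d$-distance from $u$ to its boundary value behaves like a scalar $n$-harmonic function. Several ingredients have predecessors. The limit that defines our norm appears in Sigalotti's work \cite{Si} on perforated media. The extraction of annuli is in the spirit of Lions's concentration function \cite{Li} and of the profile decompositions in \cite{AT,BMM}. We also use De~Giorgi's slicing argument and the Lipschitz truncation of Acerbi and Fusco \cite{AF}.

Section~\ref{sec2} contains the hypotheses and the main results. In Section~\ref{sec3} we collect known tools, construct $d$ and prove Lemma~\ref{lemT}. Section~\ref{sec4} proves a decay estimate for the mean values, deduces boundedness, and ends with the counterexample. The Wiener criterion and H\"older continuity are proved in Section~\ref{sec5}.

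\section{Hypotheses and Main Results}\label{sec2}

We write $B_r(x)$ for an open ball, $n'=n/(n-1)$, and $\omega_n$ for the area of the unit sphere. The mean of $v$ over a set $S$ is $(v)_S$, and its mean over $\partial B_r(x)$ is $\av{v}_{x,r}$. The center is omitted when it is clear. The \textit{width} of an annulus $B_R\setminus B_r$ is $\log(R/r)$. Sobolev functions are taken quasicontinuous, and those in $W^{1,n}_0$ are extended by zero. With $\Cp$ the variational $n$-capacity, we set, for $x_0\in\overline\Omega$,
$$
\gamma(r)=\Cp\big(\overline B_r(x_0)\setminus\Omega,B_{2r}(x_0)\big)^{\frac1{n-1}},\qquad
\W(r,R)=\W_{x_0}(r,R)=\int_r^R\gamma(t)\,\frac{dt}t .
$$
Recall that $\gamma(r)\le C(n)$ and $\gamma(r)\le C(n)\W(r,2r)$, see \cite[Chapter~2]{HKM}.

Fix $\Lambda\ge n$ and $\beta\in(0,1]$. We make the following assumptions.

\smallskip
$\bullet$ \textit{Principal part.} The function $f\colon\overline\Omega\times\mr^N\times\mr^{N\times n}\to\mr$ satisfies
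\begin{equation}\label{f1}
f(x,z,t\xi)=t^nf(x,z,\xi)\quad(t\ge0),\qquad \Lambda^{-1}|\xi|^n\le f(x,z,\xi)\le\Lambda|\xi|^n,
\end{equation}
\begin{equation}\label{f2}
\begin{cases}
|f(x,z,\xi)-f(x,z,\xi')|\le\Lambda(|\xi|+|\xi'|)^{n-1}|\xi-\xi'|,\\[2pt]
|f(x,z,\xi)-f(x',z',\xi)|\le\Lambda(|x-x'|+|z-z'|)^\beta|\xi|^n.
\end{cases}
\end{equation}

$\bullet$ \textit{Controlled growth.} $F$ is a Carath\'eodory function and, for some $s\ge1$,
\begin{equation}\label{f3}
|F(x,z,\xi)-f(x,z,\xi)|\le a^\beta|\xi|^{n(1-\beta)}+a,\qquad a=\varphi(x)+\Lambda|z|^s .
\end{equation}

$\bullet$ \textit{Morrey data.} The function $\varphi\ge0$ and the $\mr^N$-valued Radon measure $\nu$, extended by zero, and the datum $g\in W^{1,n}(\mr^n;\mr^N)$ satisfy
\begin{equation}\label{f4}
\int_{B_r}\big(\varphi+|Dg|^n\big)\,dx+|\nu|(B_r)\le K r^\beta\qquad\text{for all balls with } r\le1 .
\end{equation}
In particular, $g$ is H\"older continuous with exponent $\beta/n$.

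\smallskip
We call $u\in g+W^{1,n}_0(\Omega;\mr^N)$ a \textit{local minimizer} if there is $\delta_0>0$ such that $\mathcal F(u)\le\mathcal F(u+\phi)$ for all $\phi\in W^{1,n}_0(\Omega;\mr^N)$ with $\|D\phi\|_{L^n}\le\delta_0$. If this holds for all $\phi$, then $u$ is an \textit{absolute minimizer}. A constant is \textit{structural} if it depends only on $n,N,\Lambda,\beta$. The \textit{known quantities} are these four together with $s$, $K$, $\sup|g|$, $\mathrm{diam}\,\Omega$ and $\delta_0$.

\begin{theorem}\label{thm1}
Let $\Omega$ be a bounded open set and assume \eqref{f1}--\eqref{f4}. Then every local minimizer $u$ of \eqref{F} is bounded. The bound depends only on known quantities, on $\|Du\|_{L^n(\Omega)}$ and on the uniform integrability of $|Du|^n$.
\end{theorem}

Our main result is the boundary estimate.

\begin{theorem}\label{thm2}
Under the same hypotheses, $u$ is locally H\"older continuous in $\Omega$, and for all $x_0\in\partial\Omega$ and $0<r<1$,
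\begin{equation}\label{main}
\sup_{\Omega\cap B_r(x_0)}|u-g|\le C_0\exp\left(-c\int_r^1\Cp\big(\overline B_t(x_0)\setminus\Omega,B_{2t}(x_0)\big)^{\frac1{n-1}}\frac{dt}t\right).
\end{equation}
Here $c>0$ is structural and $C_0$ depends on the same quantities as the bound in Theorem~\ref{thm1}. In particular, $u(x)\to g(x_0)$ as $x\to x_0$ if $\W_{x_0}(0,1)=\infty$.
\end{theorem}

The converse holds for each principal part.

\begin{theorem}\label{thm3}
Assume \eqref{f1} and \eqref{f2}, and let $x_0\in\partial\Omega$ satisfy $\W_{x_0}(0,1)<\infty$. Then there is $g\in C_0^\infty(\mr^n;\mr^N)$ such that no absolute minimizer of $\int_\Omega f(x,u,Du)\,dx$ with datum $g$ tends to $g(x_0)$ at $x_0$.
\end{theorem}

Such minimizers exist when $f$ is quasiconvex in $\xi$. Hence all these integrals have the same regular points as the scalar $n$-Laplacian.

\begin{corollary}\label{crl}
Assume \eqref{f1}--\eqref{f4}. Suppose there are $a_1,a_2>0$ such that $\W_{x_0}(r,1)\ge a_1\log(1/r)-a_2$ for all $x_0\in\partial\Omega$ and $0<r<1$. Then every local minimizer is H\"older continuous in $\overline\Omega$. This applies in particular when $\mr^n\setminus\Omega$ is uniformly $n$-thick.
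\end{corollary}

\section{Auxiliary Results}\label{sec3}

From now on, $C$ and $c$ denote positive structural constants unless stated otherwise.

\subsection{Basic tools}

Radial integration and the H\"older inequality give
\begin{equation}\label{m1}
|\av v_r-\av v_R|\le\frac1{\omega_n}\int_{B_R\setminus B_r}\frac{|Dv|}{|x|^{n-1}}\,dx\le\omega_n^{-1/n}\Big(\log\frac Rr\Big)^{1/n'}\|Dv\|_{L^n(B_R\setminus B_r)} .
\end{equation}
Let $B'\subset B$ be balls of radii $r\le R$, not necessarily concentric. By extension, \eqref{m1} and the Poincar\'e inequality, the means of $v$ over $B'$, $\partial B'$, $B$ and $\partial B$ differ by at most
\begin{equation}\label{m2}
C\big(1+\log(R/r)\big)^{1/n'}\|Dv\|_{L^n(B)} .
\end{equation}
To \textit{cut} $v$ at $\partial B_\rho$ means to replace it by $\av v_\rho+\big|\log(|x|/\rho)\big|(v-\av v_\rho)$ in the shell $B_{e\rho}\setminus B_{\rho/e}$. The new function is constant on $\partial B_\rho$, and its $n$-energy in the shell is at most $C$ times the old one.

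\begin{proposition}\label{PL}{\em (Lipschitz truncation, see \cite{AF})}
Let $v\in W^{1,n}_{\rm loc}(\mr^n;\mr^N)$ with $Dv\in L^n$, and let $\M$ be the maximal function of $|Dv|$. Then $\|\M\|_{L^n}\le C\|Dv\|_{L^n}$, and $|v(x)-(v)_{B_r(x)}|\le Cr\M(x)$ for a.e. $x$. For each $t>0$ there is a $Ct$-Lipschitz map $v^t$ with $v^t=v$ and $Dv^t=Dv$ a.e. in $\{\M\le t\}$.
\end{proposition}

Averaging with respect to $dt/t$ shows that for any measurable $A$ and any $T,\ell>0$ there is $t\in[T,e^\ell T]$ with
\begin{equation}\label{sel}
t^n|A\cap\{\M>t\}|\le t^{n-1}\!\!\int_{A\cap\{\M>t\}}\!\!\M\,dx\le\frac1\ell\int_{A\cap\{\M>T\}}\!\!\min\{\M,e^\ell T\}^{n-1}\M\,dx .
\end{equation}

\begin{proposition}\label{PZ}{\em (see \cite[Theorem~4.5]{HKM}, \cite[Chapter~14]{MaB}, \cite{Ad})}
A function in $W^{1,n}(\mr^n)$ belongs to $W^{1,n}_0(\Omega)$ if and only if it vanishes q.e. outside $\Omega$. For such a function $v$, and for $S=B_r\setminus B_{\tau r}$ with $0\le\tau<1$,
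\begin{equation}\label{MP}
\Cp(\overline S\setminus\Omega,B_{2r})\,|(v)_S|^n\le C(n,\tau)\int_S|Dv|^n\,dx .
\end{equation}
Under \eqref{f4} one also has $\|v\|_{L^2(|\nu|)}\le C(n,\beta,K,\mathrm{diam}\,\Omega)\|Dv\|_{L^n}$.
\end{proposition}

\begin{proposition}\label{PP}{\em (Scalar potentials)}
Let $x_0\in\overline\Omega$ and let $P=P_\rho$ be the $n$-capacitary potential of $\overline B_\rho\setminus\Omega$ in $B_{2\rho}$. Then
\begin{equation}\label{p1}
\int_{\{P>1-t\}}|DP|^n\,dx=t\gamma(\rho)^{n-1}\qquad(0<t\le1).
\end{equation}
If $\phi\in W_0^{1,n}(B_{2\rho})$ equals $1$ q.e. on $\overline B_\rho\setminus\Omega$, then
\begin{equation}\label{p2}
c\int|D(\phi-P)|^n\,dx\le\int|D\phi|^n\,dx-\int|DP|^n\,dx .
\end{equation}
Finally, for $r\le\rho$,
\begin{equation}\label{p3}
1-e^{-c\W(r,\rho)}\le(P)_{B_r}\le C\big(\W(r,\rho)+\gamma(\rho)^{1/n'}\big).
\end{equation}
\end{proposition}

\begin{proof}
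Testing the equation with $(P-1+t)_+/t-P$ gives \eqref{p1}. Testing with $\phi-P$ and using the uniform convexity of $|\xi|^n$ gives \eqref{p2}. The lower bound in \eqref{p3} is Maz'ya's estimate, see \cite{Ma70} or \cite[Lemma~6.25]{HKM}.

For $r\ge\rho/8$ the upper bound is the Poincar\'e inequality. Let $r<\rho/8$ and $\mu=-\Delta_nP$. The Caccioppoli inequality gives $\int|\phi|^nd\mu\le C\int|D\phi|^n$ for $\phi\in C_0^\infty(B_{2\rho})$, so $\mu(B_t)\le C\gamma(t)^{n-1}$ for $t\le\rho$. By \cite[Theorem~1.6]{KM}, for $x\in B_r$,
$$
P(x)\le C\inf_{B_{\rho/4}(x)}P+C\int_0^{\rho/2}\mu(B_t(x))^{\frac1{n-1}}\frac{dt}t .
$$
The infimum is at most $C\gamma(\rho)^{1/n'}$, and the range $t\ge r$ contributes at most $C\W(2r,\rho)$. For $t<r$, the mean of $\mu(B_t(x))$ over $x\in B_r$ is at most $(t/r)^n\mu(B_{2r})$. By Jensen's inequality this range contributes at most $C\gamma(2r)\le C\W(r,\rho)$ to $(P)_{B_r}$.
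\end{proof}

\subsection{The distance associated with an integrand}

First let $f=f(\xi)$ satisfy \eqref{f1} and \eqref{f2}. Put $A_\ell=B_1\setminus B_{e^{-\ell}}$ and define, for $\zeta\in\mr^N$,
$$
G_\ell(\zeta)=\inf\Big\{\int_{A_\ell}f(D\psi)\,dx\colon\ \psi\in W^{1,n},\ \psi=\zeta\text{ on }\partial B_{e^{-\ell}},\ \psi=0\text{ on }\partial B_1\Big\},
$$
$$
\|\zeta\|=\inf_{\ell>0}\big(\omega_n^{-1}\ell^{n-1}G_\ell(\zeta)\big)^{1/n}.
$$
By \eqref{m1}, $\|\zeta\|=|\zeta|$ when $f=|\xi|^n$. Hence $\Lambda^{-1/n}|\zeta|\le\|\zeta\|\le\Lambda^{1/n}|\zeta|$ in general. Below, $\ell_0$ is a large structural constant.

\begin{lemma}\label{lemN}
The function $\|\cdot\|$ is a norm, and the following hold for $\ell\ge\ell_0$.

{\em (i)} If $v\in W^{1,n}(A_\ell;\mr^N)$ and $\zeta=\av v_{e^{-\ell}}-\av v_1$, then
$$
\omega_n\ell^{1-n}\|\zeta\|^n\le(1+C\ell^{-1/4})\int_{A_\ell}f(Dv)\,dx .
$$

{\em (ii)} For each $\zeta$ there is a Lipschitz map $\psi$, equal to $\zeta$ in $B_{e^{-\ell}}$ and to $0$ outside $B_1$, such that
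$$
|\psi|\le C\ell|\zeta|,\qquad|D\psi|\le Ce^{3\ell}|\zeta|,\qquad\int f(D\psi)\,dx\le(1+C\ell^{-1/2})\,\omega_n\ell^{1-n}\|\zeta\|^n .
$$
\end{lemma}

\begin{proof}
The energy is dilation invariant, so placing one annulus inside another gives
\begin{equation}\label{sub}
G_{\ell+\ell'}(\zeta+\zeta')\le G_\ell(\zeta)+G_{\ell'}(\zeta').
\end{equation}
Thus $G_\ell$ is nonincreasing in $\ell$, and $G_{k\ell}\le k^{1-n}G_\ell$ for $k\in\mathbb N$. Therefore the infimum defining $\|\zeta\|$ is the limit as $\ell\to\infty$. Now \eqref{sub} yields $\|\zeta+\zeta'\|^n\le t^{1-n}\|\zeta\|^n+(1-t)^{1-n}\|\zeta'\|^n$ for $0<t<1$, and optimizing in $t$ gives the triangle inequality. Replacing $\psi(x)$ by $-\psi(-x)$ shows that $\|-\zeta\|=\|\zeta\|$.

Put $J=\lceil\sqrt\ell\,\rceil$. For (i), let $I=\int_{A_\ell}f(Dv)\,dx$. Among the $J$ outermost shells of width $2$, choose one with energy at most $I/J$, and cut $v$ at its middle sphere. Do the same at the inner end. The increment $\zeta'$ between the two cuts satisfies $G_\ell(\zeta')\le(1+C/J)I$. By \eqref{m1}, $|\zeta-\zeta'|\le CJ^{1/n'}I^{1/n}$. Since $(J/\ell)^{1/n'}\le C\ell^{-1/4}$, (i) follows.

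For (ii), we first show that
\begin{equation}\label{rate}
G_\ell(\zeta)\le(1+C\ell^{-1/2})\,\omega_n\ell^{1-n}\|\zeta\|^n .
\end{equation}
Let $L=2Jk$ and take an almost optimal map for $G_L(\zeta)$. Divide $A_L$ into $k$ blocks, each made of $J$ shells of width $2$, and cut in a shell of least energy in each block. This gives widths $\ell_i\le4J$ and increments $\zeta_i$ with
$$
\sum\ell_i=L,\qquad\sum\zeta_i=\zeta,\qquad\sum G_{\ell_i}(\zeta_i)\le(1+C/J)G_L(\zeta).
$$
By Carath\'eodory's theorem for cones, the vector $\sum(\ell_i,\zeta_i,G_{\ell_i}(\zeta_i))\in\mr^{N+2}$ is a combination of at most $N+2$ of its summands, with weights $t_i>0$. Set $\ell'=\ell-4J(N+2)$ and $k_i=\lceil t_i\ell'/L\rceil$. Then $\sum k_i\ell_i\le\ell$, so \eqref{sub} gives
$$
G_\ell(\zeta)\le\sum k_iG_{\ell_i}(t_i\zeta_i/k_i)\le(L/\ell')^{n-1}(1+C/J)G_L(\zeta).
$$
Letting $k\to\infty$ proves \eqref{rate}.

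Now let $|\zeta|=1$. Take an almost optimal map $\psi_0$ for $G_{\ell-2}(\zeta)$ on the annulus $B_{1/e}\setminus B_{e^{1-\ell}}$, and extend it by constants. Outside $A_\ell$, the maximal function of $|D\psi_0|$ is at most $Ce^\ell\le e^{2\ell}$. Let $\psi=\psi_0^t$, with $t$ given by \eqref{sel} for $A=\mr^n$ and $T=e^{2\ell}$. Then $\psi=\psi_0$ outside $A_\ell$, $|D\psi|\le Ce^{3\ell}$, and the energy grows by a factor of at most $1+C/\ell$. Finally, $\psi(x)$ is within $C$ of its mean over $B_{e^{-3\ell}}(x)$, and that mean is at most $C\ell$ by \eqref{m2}.
\end{proof}

Now let $f=f(z,\xi)$ satisfy \eqref{f1} and \eqref{f2}. Let $\|\cdot\|_z$ be the norm of $f(z,\cdot)$, and set
$$
d(z,z')=\inf\int_0^1\|\dot\Gamma(t)\|_{\Gamma(t)}\,dt ,
$$
where $\Gamma$ runs over Lipschitz curves from $z$ to $z'$. This length metric is comparable to the Euclidean one, so any two points are joined by a shortest curve. By \eqref{f2}, $\|\zeta\|_{z'}\le(1+C|z-z'|^\beta)\|\zeta\|_z$. Almost optimal curves stay within $C|z-z'|$ of $z$, whence
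\begin{equation}\label{dist}
\big|d(z,z')-\|z'-z\|_z\big|\le C|z-z'|^{1+\beta}.
\end{equation}

\subsection{A substitute for truncation}

\begin{lemma}\label{lemT}
Let $f(z,\xi)$ and $\tilde f(z,\xi)$ satisfy \eqref{f1} and \eqref{f2}, with target dimensions $N_1,N_2\le N$ and distances $d,\tilde d$. Let $\Pi\colon(\mr^{N_1},d)\to(\mr^{N_2},\tilde d)$ be $1$-Lipschitz. Suppose $u\in W^{1,n}_{\rm loc}(\mr^n;\mr^{N_1})$ equals a constant $z$ outside $B_\rho$ and $\|Du\|_{L^n}\le\ep$. Let $\ell\ge\ell_0$ and $0<\ell^2\ep\le1$.

Then there is $v\in W^{1,n}_{\rm loc}(\mr^n;\mr^{N_2})$, equal to $\Pi(z)$ outside $B_{3\rho/2}$, such that
$$
\|v-\Pi(u)\|_{L^\infty}\le C\ell^2\ep,\qquad
\int\tilde f(v,Dv)\,dx\le\int f(u,Du)\,dx+C\eta\ep^n ,
$$
where $\eta=\ell^{-1/4}+(\ell^2\ep)^\beta$.
\end{lemma}

\begin{proof}
We write $\Pi(u)$, up to a uniformly small error, as a sum of jumps across annuli of width $\ell$. The energy of $u$ pays for these jumps by Lemma~\ref{lemN}(i), and we rebuild them by Lemma~\ref{lemN}(ii). By scaling, assume $\rho=1$.

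\smallskip
\textit{Step 1: The annuli.} Let $d\mu=(|Du|^n+\ep^n/|B_1|)\,dx$ and $\ep_k=(3/4)^{k/n}\ep$. For $k\ge0$, define $\rho_k(x)$ and $u_k(x)$ by
$$
\mu\big(B_{\rho_k(x)}(x)\big)=2\ep_k^n,\qquad u_k(x)=\av u_{x,\rho_k(x)} .
$$
Each $\rho_k$ is $1$-Lipschitz, $1\le\rho_0<2$, and $\rho_k\downarrow0$. So $u_k\to u$ a.e., and $|u_0-z|\le C\ep$ on $\overline B_2$.

Fix $k\ge1$. Choose \textit{centers} $y_1,y_2,\dots\in\overline B_2$ in turn: $y_i$ minimizes $\rho_k$ over the compact set of $x\in\overline B_2$ with $|x-y_j|\ge\rho_k(x)+\rho_k(y_j)$ for all $j<i$. The balls $B_{\rho_k(y_i)}(y_i)$ are disjoint and have equal mass, so the process stops. For $x\in\overline B_2$, let $y(x)$ be the first center that excludes $x$. Then
\begin{equation}\label{yx}
\rho_k(y(x))\le\rho_k(x),\qquad|x-y(x)|<2\rho_k(x).
\end{equation}

For a center $y$, put $R_y=\rho_{k-1}(y)/8$. The \textit{annuli of generation $k$} are the sets
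$$
A=B_r(y)\setminus B_{e^{-\ell}r}(y),\qquad r=e^{-j\ell}R_y\ \ (j=0,1,\dots),\quad e^{-\ell}r\ge\rho_k(y).
$$
For such an annulus we write $k(A)=k$, $r_A=r$, $R_A=R_y$, $B_A=B_r(y)$, and
$$
z_A=\av u_{y,r},\quad z_A'=\av u_{y,e^{-\ell}r},\quad\zeta_A=z_A'-z_A,\quad\pi_A=\Pi(z_A')-\Pi(z_A).
$$
By \eqref{m1}, $|\zeta_A|\le\ell\ep_k$. Also $|\pi_A|\le C|\zeta_A|$. Since $\rho_k$ and $\rho_{k-1}$ are $1$-Lipschitz,
\begin{equation}\label{rad}
\rho_k(x)\le2r_A,\qquad7R_A\le\rho_{k-1}(x)\le9R_A\qquad(x\in B_A).
\end{equation}

We claim that for $x\in\overline B_2$ and $k\ge1$,
\begin{equation}\label{rep}
\Big|\Pi(u_k(x))-\Pi(u_{k-1}(x))-\sum_{k(A)=k,\ x\in B_A}\pi_A\Big|\le C\ell\ep_k .
\end{equation}
Suppose first that the sum is empty, and let $y=y(x)$. Then either $e^{-\ell}R_y<\rho_k(y)$ or $R_y\le|x-y|$. In both cases \eqref{yx} gives $\rho_{k-1}(x)\le8R_y+|x-y|\le Ce^\ell\rho_k(x)$, and \eqref{rep} follows from \eqref{m1}.

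Suppose next that $x\in B_A$, where $A$ has generation $k$ and center $y$. By \eqref{yx} and \eqref{rad}, the ball of radius $\rho_k(y(x))$ about $y(x)$ lies in $B_{7R_y}(y)$. The latter ball has mass at most $2\ep_{k-1}^n<4\ep_k^n$, so it cannot contain two disjoint balls of mass $2\ep_k^n$. Hence $y=y(x)$. In particular, \textit{$x$ lies in at most one annulus of each generation.} Take $A$ with the smallest $r_A$ such that $x\in B_A$. The sum in \eqref{rep} telescopes to $\Pi(z'_A)-\Pi(\av u_{y,R_y})$. By minimality, the inner radius $r'$ of $A$ satisfies $r'\le|x-y|$ or $e^{-\ell}r'<\rho_k(y)$. Therefore
$$
\tfrac12e^{-\ell}\rho_k(x)\le r'\le2e^\ell\rho_k(x).
$$
Apply \eqref{m2} in the ball about $y$ of radius $\max\{r',3\rho_k(x)\}\le6R_y$, and then in $B_{\rho_{k-1}(x)}(x)\supset B_{R_y}(y)$. We obtain
\begin{equation}\label{near}
|z'_A-u_k(x)|\le C\ell\ep_k,\qquad|\av u_{y,R_y}-u_{k-1}(x)|\le C\ep_k ,
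\end{equation}
which proves \eqref{rep}.

\smallskip
\textit{Step 2: Separation of the generations.} Put $h_A=|\zeta_A|/r_A$ and call $A$ \textit{steep} if $h_A\ge e^{10\ell}\ep/R_A$. For the annuli of generation $k$ with a given center that are not steep,
\begin{equation}\label{disc}
\sum|\zeta_A|\le\sum_{j\ge0}\min\{\ell\ep_k,e^{(10-j)\ell}\ep\}\le Ck\ell\ep_k .
\end{equation}
If $A$ is steep, then $\zeta_A\ne0$ and $r_A<1/4$, so $B_A\subset B_{3/2}$.

Let $A$ and $A'$ be steep, $k(A)<k(A')$, and $x\in B_A\cap B_{A'}$. By \eqref{rad}, $2r_A\ge\rho_{k(A)}(x)\ge\rho_{k(A')-1}(x)\ge7R_{A'}$. Hence
\begin{equation}\label{lac}
h_A\le\ell\ep/R_{A'}\le e^{-9\ell}h_{A'} .
\end{equation}
From now on, all annuli are steep.

\smallskip
\textit{Step 3: The energy of $u$ controls the jumps.} Let $\M$ be the maximal function of $|Du|$, and set
$$
S_A=A\cap\{e^{-\ell}h_A<\M\le e^{3\ell}h_A\},\qquad
Q_A=\int_{A\cap\{\M>e^{2\ell}h_A\}}\min\{\M,e^{3\ell}h_A\}^{n-1}\M\,dx .
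$$
By \eqref{lac}, the sets $S_A$ are pairwise disjoint. Summing a geometric series at each point also gives $\sum Q_A\le C\int\M^n\le C\ep^n$.

Fix $A$. Choose $t$ by \eqref{sel} with $T=e^{2\ell}h_A$, and let $\zeta_A^t$ be the increment of the spherical means of $u^t$ across $A$. By \eqref{m1} and \eqref{sel},
$$
|\zeta_A^t-\zeta_A|\le C(e^{-\ell}r_A)^{1-n}\int_{A\cap\{\M>t\}}\M\,dx\le C\big(e^\ell|\zeta_A|\big)^{1-n}Q_A .
$$
Thus $\|\zeta_A\|_{z_A}^n\le\|\zeta_A^t\|_{z_A}^n+Ce^{-\ell}Q_A$. Splitting $A$ according to the size of $\M$ gives
$$
\int_Af(z_A,Du^t)\,dx\le\int_{S_A}f(z_A,Du)\,dx+Ce^{-n\ell}|\zeta_A|^n+CQ_A/\ell .
$$
For a.e. $x\in S_A$, Proposition~\ref{PL} shows that $u(x)$ is within $C\ep$ of its mean over the ball of radius $e^{-4\ell}r_A$ about $x$. So $|u-z_A|\le C\ell\ep$ on $S_A$ by \eqref{m2}, and $f(z_A,Du)\le(1+C\eta)f(u,Du)$ there. Now apply Lemma~\ref{lemN}(i) to $u^t$, absorb the term $Ce^{-n\ell}|\zeta_A|^n$, and sum over $A$:
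\begin{equation}\label{low}
\omega_n\ell^{1-n}\sum_A\|\zeta_A\|^n_{z_A}\le\int f(u,Du)\,dx+C\eta\ep^n .
\end{equation}

\smallskip
\textit{Step 4: Construction of $v$.} Let $\psi_A$ be the map of Lemma~\ref{lemN}(ii) for the integrand $\tilde f(\Pi(z_A),\cdot)$ and the vector $\pi_A$, rescaled to $A$. Since $\Pi$ is $1$-Lipschitz, \eqref{dist} gives
\begin{equation}\label{up}
\int\tilde f(\Pi(z_A),D\psi_A)\,dx\le(1+C\eta)\,\omega_n\ell^{1-n}\|\zeta_A\|_{z_A}^n .
\end{equation}
Define $v_k=\Pi(z)+\sum_{k(A)\le k}\psi_A$, a finite sum. Outside $A$ we have $\psi_A=\pi_A\mathbf 1_{B_A}$, and in $A$ we have $|\psi_A|\le C\ell^2\ep_{k(A)}$. So \eqref{rep} and \eqref{disc} yield
\begin{equation}\label{unif}
|v_k-\Pi(u_k)|\le C\ep+C\sum_{j\ge1}(\ell^2+j\ell)\ep_j\le C\ell^2\ep\qquad\text{on }\overline B_2 .
\end{equation}

Fix $k$. Assign to each point of $\bigcup_{k(A)\le k}B_A$ the smallest ball $B_A$ containing it among those of the latest generation $k(A)\le k$. Let $T_A$ be the set of points assigned to $B_A$. Write $Dv_k=X+Y$ with $X=\sum\mathbf 1_{T_A}D\psi_A$. On $T_A$ only earlier generations contribute to $Y$, so $|Y|\le Ce^{-6\ell}h_A$ there by \eqref{lac}. With \eqref{low}, this gives
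$$
\|Y\|_{L^n}^n\le Ce^{-6n\ell}\sum|\zeta_A|^n\le Ce^{-n\ell}\ep^n .
$$
On $T_A\cap A$ we have $v_k=v_{k(A)}$, so $|v_k-\Pi(z_A)|\le C\ell^2\ep$ by \eqref{unif} and \eqref{near}. Using \eqref{f2}, \eqref{up} and \eqref{low}, we conclude that
$$
\int\tilde f(v_k,Dv_k)\,dx\le\int f(u,Du)\,dx+C\eta\ep^n .
$$
The same splitting, applied to the generations $k+1,\dots,k'$, gives
$$
\|D(v_{k'}-v_k)\|_{L^n}^n\le C\sum_{k(A)>k}|\zeta_A|^n\to0\qquad(k\to\infty).
$$
So $v_k$ converges strongly in $W^{1,n}(B_2)$, and its limit $v$ has the required properties.
\end{proof}

\section{Global Essential Boundedness}\label{sec4}

\subsection{Energy estimates}

Let $u$ be a local minimizer and put $U=u-g\in W^{1,n}_0(\Omega;\mr^N)$. Fix $x_0\in\overline\Omega$, center all balls there, and set
$$
f_0(z,\xi)=f(x_0,z+g(x_0),\xi),\qquad\alpha=\beta^2/n .
$$
There are $H>0$ and $R_0\in(0,1/2)$, depending only on the quantities in Theorem~\ref{thm1}, such that
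\begin{equation}\label{AM}
\int_{B_r}f_0(U,DU)\,dx\le\int_{B_r}f_0(V,DV)\,dx+Hr^\alpha
\end{equation}
whenever $r\le R_0$, $V\in W^{1,n}_0(\Omega;\mr^N)$ and $V=U$ outside $B_r$.

Indeed, we may assume $\int_{B_r}|DV|^n\le\Lambda^2\int_{B_r}|DU|^n$. For small $R_0$ we then have $\mathcal F(u)\le\mathcal F(g+V)$. Let $Z$ be $U$ or $V$. The H\"older and Sobolev inequalities and Proposition~\ref{PZ} give
$$
\int_{B_r}(\varphi+|g+Z|^s)\,dx=O(r^\beta),\qquad\int_{\overline B_r}|g+Z|\,d|\nu|=O(r^{\beta/2}).
$$
Also, $\|Dg\|_{L^n(B_r)}$ and the oscillation of $g$ in $B_r$ are $O(r^{\beta/n})$. By \eqref{f2} and \eqref{f3}, the contribution of $\overline B_r$ to $\mathcal F(g+Z)$ is thus $\int_{B_r}f_0(Z,DZ)\,dx+O(r^\alpha)$. This proves \eqref{AM}.

The next four lemmas use only \eqref{AM}, and all radii in them are at most $R_0$. Let $d$ be the distance of $f_0$, and put
$$
m(r)=d\big(0,(U)_{B_r}\big),\qquad E(r)=\Big(\int_{B_r}|DU|^n\,dx+Hr^\alpha\Big)^{1/n}.
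$$
Note that $E$ is nondecreasing and that $m(r)$ is comparable to $|(U)_{B_r}|$.

\begin{lemma}\label{lemE}
There is a structural $\theta<1$ such that
\begin{align}
\label{e1}\gamma(r)^{1/n'}m(r)&\le CE(r),\\
\label{e2}E(r/2)^{n'}&\le\theta E(r)^{n'}+C\gamma(r)\big(m(r)+E(r)\big)^{n'} .
\end{align}
Moreover, for each $\kappa>0$ there are $\tau,\theta_\kappa\in(0,1)$, depending only on $\kappa$ and the structure, such that
\begin{equation}\label{e3}
\gamma(r)\ge\kappa\quad\Longrightarrow\quad E(\tau r)\le\theta_\kappa E(r).
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{e1} is \eqref{MP}. For \eqref{e2}, let $\chi$ be a cut-off function between $B_{r/2}$ and $B_r$, and let $z=\av U_r$. Using $V=\chi(1-P_r)z+(1-\chi)U$ in \eqref{AM}, we get
$$
E(r/2)^n\le C\big(E(r)^n-E(r/2)^n\big)+C\gamma(r)^{n-1}|z|^n .
$$
Fill the hole, note that $|z|\le C(m(r)+E(r))$, and raise to the power $1/(n-1)$.

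For \eqref{e3}, choose $\tau$ with $\Cp(\overline B_{\tau r},B_{2r})\le\kappa^{n-1}/2$, and let $S=B_r\setminus B_{\tau r}$. By subadditivity, $\Cp(\overline S\setminus\Omega,B_{2r})\ge\kappa^{n-1}/2$. So \eqref{MP} gives $r^{-n}\int_S|U|^n\le C_\kappa\int_S|DU|^n$. Take for $V$ the product of $U$ with a cut-off function that vanishes on $B_{\tau r}$ and equals $1$ outside $B_r$. Then $E(\tau r)^n\le C_\kappa(E(r)^n-E(\tau r)^n)$.
\end{proof}

\subsection{Decay of the mean values}

The next lemma identifies the direction of the drift. Its error is a power of $\lambda$, which will allow us to sum it over infinitely many ranges of scales.

\begin{lemma}\label{lemK}
There are structural constants $\sigma,\lambda_0>0$ with the following property. Suppose that
$$
\lambda\ge\lambda_0,\qquad m(R)\le M,\qquad E(R)\le\ep\le\min\{M,1\}/\lambda .
$$
If $0\le\log(R/r)\le\lambda^\sigma(M/\ep)^{n'}$, then
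$$
m(R)-CM\W(r,R)-\lambda^{-\sigma}M\le m(r)\le e^{-c\W(r,R)}m(R)+\lambda^{-\sigma}M .
$$
\end{lemma}

\begin{proof}
Set
$$
\ell=\lambda^{1/30},\qquad J=\ell^{10},\qquad\eta=\lambda^{-\beta/(120n)},\qquad\sigma=\beta/(400n^2).
$$
Then $\ell^{-1/4}$, $\ell^{-2/n}$ and $(\ell^2\ep)^\beta$ are at most $\eta$, and $\lambda^\sigma\eta^{1/n}\le\lambda^{-2\sigma}$.

\smallskip
\textit{Step 1: A good annulus.} There is an integer $1\le j\le\ell$ such that, with $4\rho=e^{-jJ}R$ and $S=B_{4\rho}\setminus B_{4\rho e^{-J}}$,
\begin{equation}\label{good}
\int_S|DU|^n\,dx+H(4\rho)^\alpha\le C\ep^n/\ell .
\end{equation}
Put $z=\av U_\rho$, $b=d(0,z)$ and $w=b(1-P_\rho)$. By \eqref{m2} and \eqref{e1},
\begin{equation}\label{top}
|m(t)-b|+b\gamma(t)^{1/n'}\le C\ell^{11}\ep\quad(\rho\le t\le R),\qquad b\W(\rho,R)\le C\ell^{22}\ep .
\end{equation}
Since $\ell^{22}\ep\le\lambda^{-1/4}M$, this proves the lemma for $r\ge\rho$. For $r<\rho$ in the stated range, we will show that
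\begin{equation}\label{goal}
|m(r)-(w)_{B_r}|\le C\lambda^{-2\sigma}M .
\end{equation}
Together with \eqref{p3} and \eqref{top}, this gives both inequalities.

Suppose first that $b\le\ell^4\ep$. Let $\chi$ be affine in $\log|x-x_0|$ on $S$, equal to $0$ in the hole of $S$ and to $1$ outside $B_{4\rho}$. Use $V=\chi U$ in \eqref{AM}. By \eqref{m1}, the Poincar\'e inequality on shells and \eqref{good},
$$
\int_{B_{4\rho}}|DU|^n\,dx\le C\ep^n/\ell+CJ^{1-n}b^n\le C\ep^n/\ell .
$$
So \eqref{m2} gives $m(r)\le b+C\lambda^\sigma\ell^{-1/n}M$, and \eqref{goal} follows because $0\le w\le b$.

From now on $b>\ell^4\ep$. We write $I=\int|Dw|^n\,dx$. We also write $\delta=C\ell^2\ep$ for a bound on the uniform errors in the two applications of Lemma~\ref{lemT} below.

\smallskip
\textit{Step 2: From $U$ to a scalar function.} Let $\widetilde U=z+\chi(U-z)$, where $\chi$ is now a cut-off function between $B_\rho$ and $B_{4\rho/3}$. Apply Lemma~\ref{lemT} to $\widetilde U$, with the integrands $f_0$ and $|\xi|^n$ and with $\Pi=d(0,\cdot)$. We obtain a scalar function $v$, equal to $b$ outside $B_{2\rho}$, with $|v-d(0,\widetilde U)|\le\delta$. The function
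$$
w_1=\frac b{b-\delta}\,(v-\delta)_+
$$
equals $b$ outside $B_{2\rho}$. It vanishes q.e. on $\overline B_\rho\setminus\Omega$, because $w_1\le2d(0,\widetilde U)$. Hence \eqref{p2} and \eqref{good} give
\begin{equation}\label{k1}
I+c\int|D(w_1-w)|^n\,dx\le\int|Dw_1|^n\,dx\le\int_{B_\rho}f_0(U,DU)\,dx+C\eta\ep^n .
\end{equation}
In particular, $I\le C\ep^n$.

\smallskip
\textit{Step 3: From $w$ to a competitor.} We prove the reverse bound
\begin{equation}\label{k2}
\int_{B_\rho}f_0(U,DU)\,dx\le I+C\eta\ep^n .
\end{equation}
Let $\Gamma\colon[0,b]\to\mr^N$ be a shortest curve from $0$ to $z$, parametrized by $d$-length and extended to $\mr$ by constants. Apply Lemma~\ref{lemT} to $w$, with the integrands $|\xi|^n$ and $f_0$ and with $\Pi=\Gamma$. We obtain $v_1$, equal to $z$ outside $B_{3\rho}$, with $|v_1-\Gamma(w)|\le\delta$ and with $f_0$-energy at most $I+C\eta\ep^n$. Two corrections restore the zero boundary values.

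First put $v_2=\chi_1v_1$, where $\chi_1=\min\{w/\delta,1\}$. On $\{w<\delta\}$ we have $|v_1|\le C\delta$, so there
$$
|Dv_2-\chi_1Dv_1|\le C|Dw|,\qquad f_0(v_2,\chi_1Dv_1)\le(1+C\delta^\beta)f_0(v_1,Dv_1).
$$
By \eqref{p1}, $\int_{\{w<\delta\}}|Dw|^n=I\delta/b\le C\ell^{-2}\ep^n$. Therefore
$$
\int f_0(v_2,Dv_2)\,dx\le I+C\eta\ep^n,\qquad|v_2-\Gamma(w)|\le C\delta ,
$$
and $v_2=0$ where $w=0$.

Next let $h=2\Lambda\chi_2|U-z|$, where $\chi_2$ is a cut-off function equal to $0$ in $B_{\rho/2}$ and to $1$ outside $B_\rho$. By \eqref{good},
$$
\int_{B_{4\rho}}\big(|Dh|^n+\rho^{-n}h^n\big)\,dx\le C\ep^n/\ell .
$$
Put $q=w+h-b$. Choose $t\in\{0,\delta,\dots,\lfloor\ell\rfloor\delta\}$ so that the integral of $|Dv_2|^n+|Dw|^n$ over $\Sigma=B_{4\rho}\cap\{t<q<t+\delta\}$ is at most $C\ep^n/\ell$. Note that $t+\delta<b$. In $B_{4\rho}$, define
$$
v_3=(1-\chi_3)v_2+\chi_3\Gamma(b+t-h),\qquad\chi_3=\min\{1,(q-t)_+/\delta\}.
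$$
On $\Sigma$ we have $|b+t-h-w|\le\delta$, hence $|Dv_3|\le C(|Dv_2|+|Dw|+|Dh|)$. Outside $\Sigma$, either $v_3=v_2$ or $|Dv_3|\le C|Dh|$. Thus the $f_0$-energy of $v_3$ in $B_{4\rho}$ is still at most $I+C\eta\ep^n$.

We check that $v_3=0$ q.e. in $B_{4\rho}\setminus\Omega$. At q.e. such point of $\overline B_\rho$ we have $w=0$ and $v_2=0$, and $\chi_3>0$ forces $b+t-h<0$. At q.e. such point outside $B_\rho$ we have $h\ge2b$, so $\chi_3=1$ and again $b+t-h<0$.

In $B_{4\rho}\setminus B_{3\rho}$ we have $v_2=z$ and $w=b$, so $|v_3-z|\le Ch$ and $|Dv_3|\le C|Dh|$. We can therefore join $v_3$ to $U$ across this shell by a cut-off function, at a cost of at most $C\ep^n/\ell$. The resulting map lies in $W^{1,n}_0(\Omega;\mr^N)$ by Proposition~\ref{PZ}. Now \eqref{AM} and \eqref{good} give \eqref{k2}.

\smallskip
\textit{Step 4: Conclusion.} By \eqref{k1} and \eqref{k2}, $\|D(w_1-w)\|_{L^n}\le C\eta^{1/n}\ep$. Since $w_1=w$ outside $B_{2\rho}$, \eqref{m2} and the restriction on $r$ give
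$$
|(w_1-w)_{B_r}|\le C\lambda^\sigma\eta^{1/n}M\le C\lambda^{-2\sigma}M .
$$
In $B_\rho$, the function $(1-\delta/b)w_1$ is within $2\delta$ of $d(0,U)$. By the Poincar\'e inequality, the mean of $d(0,U)$ over $B_r$ is within $C\ep$ of $m(r)$. This proves \eqref{goal}.
\end{proof}

We now remove the restriction on $R/r$.

\begin{lemma}\label{lemS}
There is a structural $\lambda_1$ with the following property. Let $\lambda\ge\lambda_1$, $m(R)\le M$ and $E(R)\le\ep:=\min\{M,1\}/\lambda$. If $r\le R$ and $\W(r,R)\le1$, then
\begin{equation}\label{str}
m(R)-CM\W(r,R)-C\lambda^{-\sigma}M\le m(r)\le e^{-c\W(r,R)}m(R)+C\lambda^{-\sigma}M .
\end{equation}
If in addition $\log(R/r)\ge\lambda^\sigma(2M/\ep)^{n'}$, then $E(r)\le\ep/2$.
\end{lemma}

\begin{proof}
Put $\ep_i=2^{-i}\ep$, $L_i=(2^i\lambda)^\sigma(2M/\ep_i)^{n'}$, $r_0=R$ and $r_{i+1}=e^{-L_i}r_i$. We show by induction that $m(r_i)\le2M$ and $E(r_i)\le\ep_i$ as long as $r_i\ge r$.

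Suppose this holds up to the index $i$. For each $j\le i$, Lemma~\ref{lemK} applies on $[r_{j+1},r_j]$ with the parameters $2^j\lambda$, $2M$ and $\ep_j$. The errors add up to at most $C\lambda^{-\sigma}M\le M$, so $m\le2M$ on $[r_{i+1},R]$. Assume $r_{i+1}\ge r$ and sum \eqref{e2} over the radii $t=2^{-j}r_i\ge r_{i+1}$, $j\ge1$. There are at least $L_i$ of them, and $\sum\gamma(t)\le C\W(r,R)\le C$. Since $E$ is monotone,
$$
L_iE(r_{i+1})^{n'}\le\sum E(t)^{n'}\le CM^{n'} .
$$
Thus $E(r_{i+1})^{n'}\le C\lambda^{-\sigma}\ep_i^{n'}\le\ep_{i+1}^{n'}$. This completes the induction and proves the last assertion. Combining the estimates of Lemma~\ref{lemK} on the successive intervals gives \eqref{str}.
\end{proof}

\begin{lemma}\label{lemD}
There is a structural $\lambda$ such that, if $\lambda E(R)\le1$, then
\begin{equation}\label{dec}
m(r)+E(r)\le Ce^{-c\W(r,R)}\big(m(R)+E(R)\big)\qquad\text{for all }r\le R .
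\end{equation}
\end{lemma}

\begin{proof}
Call $(R,M)$ \textit{admissible} if $m(R)\le M$ and $\lambda E(R)\le\min\{M,1\}$. Starting from such a pair, divide $(0,R]$ into successive intervals on which $\W$ equals $1$, the last one possibly having $\W<1$. Apply Lemma~\ref{lemS} on each of them, with $2M$ in place of $M$. Earlier errors are damped by the factor $e^{-c}$ at every step, so their total is at most $C\lambda^{-\sigma}M$. Fixing $\lambda$ large, we get by induction
\begin{equation}\label{stab}
m(r)\le\big(e^{-c\W(r,R)}+\tfrac14\big)M\qquad\text{for all }r\le R .
\end{equation}

We claim that there are structural $W_0$ and $\vartheta\in[1/2,1)$ such that $(r,\vartheta M)$ is admissible whenever $\W(r,R)\ge W_0$. The bound for $m(r)$ follows from \eqref{stab}. If $M\ge2$, the bound for $E(r)$ follows from monotonicity.

Let $M<2$ and $\ep=\min\{M,1\}/\lambda$, and put $L=\lambda^\sigma(4\lambda)^{n'}\ge\lambda^\sigma(2M/\ep)^{n'}$. If $\W(e^{-L}R,R)\le1$, then $E(e^{-L}R)\le\ep/2$ by Lemma~\ref{lemS}. Otherwise $\gamma(t)\ge1/L$ for some $t\in[e^{-L}R,R]$, and \eqref{e3} applies with $\kappa=1/L$. In both cases $E(\tau e^{-L}R)\le\vartheta\ep$ with structural $\tau$ and $\vartheta$. Since $\gamma$ is bounded, $\W(r,R)\ge W_0$ forces $r\le\tau e^{-L}R$ when $W_0$ is large. This proves the claim.

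Start with $M=\max\{m(R),\lambda E(R)\}$, apply the claim $\lfloor\W(r,R)/W_0\rfloor$ times, and use \eqref{stab} on the remaining interval. This gives \eqref{dec}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

By the uniform integrability of $|DU|^n$, we may decrease $R_0$ so that $\lambda E(R_0)\le1$ for every center in $\overline\Omega$. Let $x\in\Omega$ be a Lebesgue point of $U$. Apply \eqref{dec} with center $x$ and let $r\to0$:
\begin{equation}\label{pt}
|U(x)|\le C\Big(|(U)_{B_R(x)}|+\|DU\|_{L^n(B_R(x))}+(HR^\alpha)^{1/n}\Big)\qquad(R\le R_0).
\end{equation}
The choice $R=R_0$ proves the theorem.\hfill$\qed$

\subsection{Sharpness of the Hypotheses}

For scalar equations, measurable dependence on $x$ is enough. For systems, the continuity in $x$ required by \eqref{f2} cannot be dropped.

\begin{example}\label{ex}\em
Let $n=N=2$. We construct a bounded domain $\Omega$ with $0\in\partial\Omega$ and $\W_0(0,1)=\infty$, a smooth datum $g$, and a measurable, symmetric, bounded and uniformly positive $2\times2$ matrix field $\mathsf A$, such that the minimizer of
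$$
\int_\Omega\mathsf ADu\cdot Du\,dx=\int_\Omega\sum_{i=1}^2\mathsf A(x)D_iu\cdot D_iu\,dx
$$
is \textit{unbounded} near $0$.

The matrix $T=\left(\begin{smallmatrix}1/3&3\\0&2/3\end{smallmatrix}\right)$ equals $X\,\mathrm{diag}(1/3,2/3)X^{-1}$ for some $X$. With $Q=(XX^t)^{-1}$, the matrices $\mathsf M=QT$ and $\mathsf M'=Q(I-T)$ are symmetric and positive definite, and
\begin{equation}\label{bal}
\mathsf M(I-T)=\mathsf M'T .
\end{equation}
Given $z\in\mr^2$, we can conjugate all three matrices by a rotation so that $|Tz|\ge3|z|$. The ellipticity constants do not change.

Let $g$ vanish in $B_{1/2}$ and equal a unit vector near $\partial B_1$. Start with $\Omega_0=B_1$, $\mathsf A_0=I$ and $s_0=1/4$. Suppose $\Omega_k$, $\mathsf A_k$ and $s_k$ are given, with $B_{2s_k}\subset\Omega_k$ and $\mathsf A_k=I$ in $B_{2s_k}$. Let $u_k$ be the minimizer, put $z=u_k(0)$, and rotate the matrices as above. For large $L$, set $a=1/L<s_k$, $b=ae^{-L}$, $y=(b/2,0)$ and
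$$
K_k=\overline B_{be^{-L}/8}(y),\qquad A=B_a\setminus B_b,\qquad A'=B_{b/8}(y)\setminus K_k .
$$
Let $\Omega_{k+1}=\Omega_k\setminus K_k$ and $s_{k+1}=b/8$. Let $\mathsf A_{k+1}$ be $\mathsf M$ on $A$, $\mathsf M'$ on $A'$, and $\mathsf A_k$ elsewhere.

Define an approximate solution $\tilde u$ as follows. It equals $u_k$ outside $B_{2a}$ and is joined, with bounded gradient, to the value $z$ on $\partial B_a$. It passes logarithmically from $z$ to $Tz$ across $A$, equals $Tz$ in $B_b\setminus B_{b/8}(y)$, and passes logarithmically from $Tz$ to $0$ across $A'$. Let $\phi\in W_0^{1,2}(\Omega_{k+1};\mr^2)$ with $\|D\phi\|_{L^2}=1$. The equation for $u_k$, \eqref{bal} and \eqref{m2} give
$$
\int\mathsf A_{k+1}D\tilde u\cdot D\phi\,dx=\frac{2\pi}L\,\mathsf M'Tz\cdot\big(\av\phi_{0,a}-\av\phi_{0,b}+\av\phi_{y,b/8}\big)+O(a)=O\Big(\frac{\sqrt{\log L}}L\Big),
$$
with constants depending on $k$ but not on $L$. Hence $\|D(u_{k+1}-\tilde u)\|_{L^2}=O(\sqrt{\log L}/L)$. Since $u_{k+1}$ is harmonic in $B_{b/4}$, \eqref{m2} yields
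$$
u_{k+1}(0)=(u_{k+1})_{B_{b/8}}=Tz+O\big(\sqrt{(\log L)/L}\,\big).
$$
Also $\|D(u_{k+1}-u_k)\|_{L^2}=O(L^{-1/2})$. Choose $L$ so large that $|u_{k+1}(0)|\ge2|z|$, and that the $W^{1,2}$-norm of $u_{k+1}-u_k$ and its means over $B_{s_0},\dots,B_{s_k}$ are at most $2^{-k}$.

The limit $u$ of the $u_k$ is the minimizer in $\Omega=B_1\setminus(\{0\}\cup\bigcup K_k)$ for $\mathsf A=\lim\mathsf A_k$, and $|(u)_{B_{s_k}}|\ge2^k-2$. Finally, the disc $K_k$ gives $\gamma(t)\ge2\pi/(2L+4)$ for $b\le t\le a$. So every step adds at least $1$ to the Wiener integral at $0$.
\end{example}

\section{The Wiener Criterion and Global H\"older Continuity}\label{sec5}

\subsection{Proof of Theorem~\ref{thm2}}

Let $x\in\Omega$ and $\delta(x)=\mathrm{dist}(x,\partial\Omega)$. For balls centered at $x$ we have $\gamma(r)=0$ when $r<\delta(x)$. So \eqref{e2} and Morrey's lemma give
\begin{equation}\label{int}
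|U(x)-U(y)|\le C_0\big(|x-y|/\delta(x)\big)^{\alpha_1}\qquad\text{if }|x-y|\le\delta(x)/4 ,
\end{equation}
with a structural $\alpha_1>0$. Hence $u$ is locally H\"older continuous.

Now let $x_0\in\partial\Omega$, $2r\le R_0$ and $x\in\Omega\cap B_r(x_0)$. Use \eqref{pt} with $R=r$, then \eqref{m2}, and then \eqref{dec} with center $x_0$:
$$
|U(x)|\le C\big(m(2r)+E(2r)\big)\le Ce^{-c\W(2r,R_0)}\big(m(R_0)+E(R_0)\big).
$$
Since $\gamma$ is bounded, this is \eqref{main}. For $2r>R_0$, \eqref{main} follows from Theorem~\ref{thm1}.\hfill$\qed$

\subsection{Proof of Theorem~\ref{thm3}}

Since $\W(0,1)<\infty$, there is a sequence of radii $R\to0$ along which $\gamma(R)\log(1/R)\to0$. Fix a unit vector $\mathbf e\in\mr^N$ and let $g=\chi\mathbf e$, where $\chi$ is a smooth cut-off function between $B_{R/2}$ and $B_R$. Let $u$ be any absolute minimizer, extended by $g$ outside $\Omega$.

The map $gP_R$ agrees with $g$ q.e. outside $\Omega$, so it is a competitor. Hence
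$$
\|Du\|^n_{L^n(\mr^n)}\le C\|D(gP_R)\|_{L^n(\mr^n)}^n\le C\gamma(R)^{n-1}.
$$
As $u$ vanishes outside a fixed ball, \eqref{m2} shows that $(u)_{B_{R/2}}\to0$ along our sequence, uniformly over all minimizers.

In $B_{R/2}$ we have $g=\mathbf e$. So, by \eqref{f2}, the function $U=u-g$ satisfies \eqref{AM} with $R_0=R/2$ and $H=1$ once $R$ is small. Moreover, $E(R/2)\to0$ and $\W(0,R/2)\to0$, while $c_1\le m(R/2)\le M$ with structural $c_1,M>0$. Fix $\lambda$ large and then $R$ small. The lower bound in \eqref{str} gives $m(r)\ge c_1/2$ for \textit{all} $r\le R/2$. Therefore $U(x)$ does not tend to $0$ as $x\to x_0$ in $\Omega$.\hfill$\qed$

\subsection{Proof of Corollary~\ref{crl}}

By \eqref{main} and the hypothesis, $|U(x)|\le C_1\delta(x)^{\alpha_2}$ in $\Omega$ for some $C_1$ and some $\alpha_2>0$. Let $x,y\in\Omega$ with $|x-y|\le1/16$. If $\delta(x)\ge|x-y|^{1/2}$, then \eqref{int} gives $|U(x)-U(y)|\le C_0|x-y|^{\alpha_1/2}$. Otherwise $\delta(x),\delta(y)\le2|x-y|^{1/2}$, so $|U(x)|+|U(y)|\le2^{1+\alpha_2}C_1|x-y|^{\alpha_2/2}$. Since $U$ is bounded and $g$ is H\"older continuous, $u=g+U$ is H\"older continuous in $\overline\Omega$.\hfill$\qed$

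\end{document}
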